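# Universal distribution of Lyapunov and stability exponents for arbitrary products of random matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the limiting joint distribution of the finite-time Lyapunov exponents of a product of $t$ independent, identically distributed, invertible $N\times N$ matrices. The only hypothesis is a finite second logarithmic moment. Neither isotropy, irreducibility nor simplicity of the spectrum is assumed. On the scale $t^{-1/2}$ a limit always exists. It is a Brownian last passage functional, whose allowed paths are read off from the algebra spanned by the matrices. The stability exponents, built from the moduli of the eigenvalues, converge along arithmetic progressions to another functional of the same Brownian motion. For connected groups this gives a necessary and sufficient condition for the two sets of exponents to have the same fluctuations. Finally we show that their agreement does not extend to large deviations, even for Zariski dense ensembles in $\mathrm{SL}_N(\mathbb R)$, $N\ge8$. This disproves a conjecture of Sert.

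## 1. Introduction

Products of random matrices govern the linear response of noisy dynamical systems and the propagation of waves through disordered media. A product of $t$ factors has two natural sets of growth rates. The singular values give the finite-time Lyapunov exponents $\mu_n(t)$, which converge to deterministic numbers $\lambda_n$ [1]. The moduli of the eigenvalues give the stability exponents $\nu_n(t)$ [2].

Akemann, Burda and Kieburg [3] computed both distributions for complex Ginibre matrices. They found the same limits and the same normal fluctuations, and conjectured that this is universal among isotropic ensembles. Reddy [4] proved their conjecture. Aoun and Sert [5] then showed that $\nu_n(t)\to\lambda_n$ almost surely for every i.i.d. ensemble with a second logarithmic moment.

The fluctuations have been understood only under structural hypotheses. The central limit theorem was proved for positive matrices by Furstenberg and Kesten [1], and under irreducibility assumptions by Le Page [6], Guivarc'h and Raugi [7] and Goldsheid and Guivarc'h [8]. Benoist and Quint [9] reached the optimal moment condition, and Aoun [10] did so for eigenvalues. Recently Barrientos and Malicet [11] obtained limit theorems when the top exponent is simple. Outside these classes the limit need not be normal, as is known for the affine group [12] and for Brownian motion on certain solvable groups [13]. To our knowledge even the existence of a limit law was open in general.

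In this paper we settle the question for all ensembles. We prove that, jointly in $k$,

$$\sqrt t\sum_{n\le k}\big(\mu_n(t)-\lambda_n\big)\ \Longrightarrow\ \max_{(j_1,\dots,j_p)}\ \max_{0=u_0\le\dots\le u_p=1}\ \sum_{i=1}^p\big[B_{j_i}(u_i)-B_{j_i}(u_{i-1})\big].$$

Here the $B_j$ are correlated Brownian motions, one for each fastest-growing irreducible block of the $k$-th exterior power. The first maximum runs over the sequences of blocks that the dynamics can connect (Theorem 1). The stability exponents see the same Brownian motions but cannot switch between them (Theorem 2). The normal law of [3] is the case of a single block. At the other extreme, triangular matrices produce the spectrum of the Gaussian unitary ensemble (GUE).

The next scale is that of large deviations. Sert [14] proved a large deviation principle for the Lyapunov exponents of Zariski dense ensembles. He conjectured that the stability exponents obey one with the same rate function. Boulanger, Mathieu, Sert and Sisto [15] confirmed this in a rank one setting. We show that it is false in general (Theorem 3).

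The main probabilistic input is the central limit theorem of [9] for the irreducible blocks. The difficulty is to exclude cancellations between different blocks, which we do by inserting short random words into the product. Inserting words to restore transversality is an idea going back to Abels, Margulis and Soifer [16]. Here it has to work in non-reductive groups, and we combine it with the filtration of the matrix algebra by powers of its radical.

Section 2 defines the model and the Brownian motion. Section 3 treats the singular values, and Section 4 treats the eigenvalues and compares the two. Section 5 is devoted to large deviations, and we conclude in Section 6. Three lemmas are proved in the appendices.

## 2. Linear time evolution with arbitrary random matrices

Let $X_1,X_2,\dots$ be independent copies of a random matrix $X\in\mathrm{GL}_N(\mathbb C)$. Real and quaternion matrices are included by regarding them as complex ones. Put $\Pi(u,t)=X_t\cdots X_{u+1}$ and $\Pi(t)=\Pi(0,t)$. Our only hypothesis is

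$$\mathbb E\,m(X)^2<\infty,\qquad m(X)=\ln\max(\|X\|,\|X^{-1}\|).\tag{2.1}$$

Already for $N=1$ it cannot be weakened. Let $\sigma_n(t)$ be the singular values and $z_n(t)$ the eigenvalues of $\Pi(t)$, in order of decreasing modulus, and set

$$\mu_n(t)=\frac{\ln\sigma_n(t)}t,\qquad \nu_n(t)=\frac{\ln|z_n(t)|}t,\qquad \lambda_n=\lim_{t\to\infty}\mu_n(t).$$

Fix $k$ and let the matrices act on $V=\bigwedge^k\mathbb C^N$, of dimension $D$. Until the end of Section 4, norms and the spectral radius $\rho$ refer to this action, and the index $k$ is mostly suppressed. Thus

$$\ln\|\Pi(t)\|=t\sum_{n\le k}\mu_n(t),\qquad \ln\rho(\Pi(t))=t\sum_{n\le k}\nu_n(t).$$

We put $\Lambda=\lambda_1+\dots+\lambda_k$. The symbol $O_P(1)$ denotes a tight family of random variables.

**Blocks.** The Zariski closure $G\subset\mathrm{GL}_N(\mathbb C)$ of the semigroup generated by the support of $X$ is a group. Let $G^\circ$ be its identity component, $F=G/G^\circ$ and $q=|F|$. The class $\varphi_t\in F$ of $\Pi(t)$ is an irreducible finite Markov chain.

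Let $\mathcal A\subset\operatorname{End}V$ be the linear span of $G^\circ$. By Wedderburn's theorem we can fix a decomposition

$$\mathcal A=\bigoplus_j\mathcal S_j\oplus\mathcal R .$$

The radical $\mathcal R$ is an ideal with $\mathcal R^D=0$. The $\mathcal S_j$ are full matrix algebras with units $e_j$, and $\mathcal S_j\mathcal S_{j'}=0$ for $j\ne j'$. The projections $\pi_j:\mathcal A\to\mathcal S_j$ are homomorphisms. On $G^\circ$ they are the distinct irreducible constituents of $V$, which we call *blocks*.

A sequence of blocks $(j_1,\dots,j_p)$ is *admissible* if

$$e_{j_p}\mathcal A\,e_{j_{p-1}}\mathcal A\cdots\mathcal A\,e_{j_1}\neq0 .\tag{2.2}$$

Admissibility is preserved when an entry is deleted or repeated next to itself. Since $e_j\mathcal Ae_{j'}\subset\mathcal R$ for $j\ne j'$, an admissible sequence changes its value fewer than $D$ times.

**Excursions.** Put $\tau_0=0$ and toss independent fair coins. If the $i$-th coin shows heads, let $\tau_i=\tau_{i-1}$. Otherwise let $\tau_i$ be the first time after $\tau_{i-1}$ at which $\varphi_t=1$. The excursions between these times are i.i.d. Write

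$$Y_i=\Pi(\tau_{i-1},\tau_i)\in G^\circ,\qquad \theta_i=\tau_i-\tau_{i-1},\qquad \bar\theta=\mathbb E\theta_1 .$$

The durations $\theta_i$ have exponential tails. By (2.1) and Wald's identity, the cost $c_i=\sum_{\tau_{i-1}<u\le\tau_i}(1+m(X_u))$ has a finite second moment. Hence

$$n^{-1/2}\max_{i\le n}c_i\to0\quad\text{in probability}.\tag{2.3}$$

The support of $Y_1$ contains the identity. It generates a Zariski dense semigroup of $G^\circ$, because every word in the support of $X$ that lies in $G^\circ$ splits into excursions. As $G^\circ$ is connected, $\pi_j(Y_1)$ is strongly irreducible: no finite union of proper nonzero subspaces is invariant.

**The Brownian motion.** We use the following result.

**Theorem BQ** [9, Theorem 4.11]. *Let $(A_i^{(j)})_j$, $i\ge1$, be i.i.d. finite tuples of invertible complex matrices. Suppose that each coordinate is strongly irreducible, satisfies (2.1), and has top exponent $\gamma_j$. Then $n^{-1/2}(\ln\|A^{(j)}_n\cdots A^{(j)}_1\|-n\gamma_j)_j$ converges in law to a centered, possibly degenerate, Gaussian vector.*

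Let $\Lambda_j=\lim\tau_n^{-1}\ln\|\pi_j(\Pi(\tau_n))\|$. The top exponent of a block triangular product is the largest top exponent of its diagonal blocks [17], so $\max_j\Lambda_j=\Lambda$. We call $j$ *leading* if $\Lambda_j=\Lambda$.

Apply Theorem BQ to the matrices $e^{-\Lambda_j\theta_i}\pi_j(Y_i)$, for all blocks of all exterior powers at once. This defines a centered Brownian motion $B=(B_j)$, with correlated components, by

$$\Big(\frac{\ln\|\pi_j(\Pi(\tau_n))\|-\Lambda_j\tau_n}{\sqrt{n\bar\theta}}\Big)_j\ \Longrightarrow\ (B_j(1))_j .\tag{2.4}$$

## 3. Lyapunov exponents from singular values

In subsection 3.1 we cut the time axis into long pieces and compare the norm of the product with a last passage problem for independent variables. In subsection 3.2 we take the limit, and subsection 3.3 gives an example.

### 3.1. Reduction to independent random variables

We need three lemmas. The first says that a short random word is rarely close to a given hypersurface.

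**Lemma 1.** *Let $G_1\subset\mathrm{GL}_D(\mathbb C)$ be an algebraic group, and let $Z_1,Z_2,\dots\in G_1$ be i.i.d. with support $S$. Let $H$ be the Zariski closure of the group generated by all $gh^{-1}$ with $g,h\in S^m$, $m\ge1$. Suppose that $H\supset G_1^\circ$.*

*Given $d$, $\varepsilon>0$ and a compact set $\Omega\subset G_1$ meeting every component, there are $\ell$ and $\delta>0$ such that $Z=Z_\ell\cdots Z_1$ satisfies*

$$\mathbb P\Big(Z\in C,\ |p(Z)|<\delta\max_{\Omega\cap C}|p|\Big)\le\varepsilon$$

*for every component $C$ of $G_1$ and every polynomial $p$ of degree at most $d$ in the matrix entries.*

For $Z_i=Y_i$ we have $1\in S$, so $H$ is the image of $G^\circ$. Take $d=1$ and let $\Omega$ be a basis of $\mathcal A$. Then for each $\varepsilon$ there are $\ell,\delta$ such that

$$\mathbb P\big(\|\Phi(\Pi(\tau_\ell))\|<\delta\|\Phi\|\big)\le\varepsilon\quad\text{for all linear }\Phi:\mathcal A\to\operatorname{End}V.\tag{3.1}$$

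The second lemma says that suitable insertions realize any admissible sequence, however large the radical parts of the factors are.

**Lemma 2.** *If $(j_1,\dots,j_r)$ is admissible, there is $c>0$ such that for all $a_1,\dots,a_r\in\mathcal A$*

$$\sup_{x_i\in\mathcal A,\ \|x_i\|\le1}\|a_rx_r\cdots a_1x_1\|\ \ge\ c\prod_{i=1}^r\|\pi_{j_i}(a_i)\|.$$

The third is a crude bound that holds on all time intervals simultaneously.

**Lemma 3.** *Let $R(n)=\max_{0\le u\le u'\le\tau_n}\big[\ln\|\Pi(u,u')\|-\Lambda(u'-u)\big]$. There are $C,c>0$ such that*

$$\limsup_{n\to\infty}\mathbb P(R(n)>x\sqrt n)\le Ce^{-cx^2}\qquad(x>0).$$

Fix an integer $r>2^N$, and put $h=1/(r+\frac12)$ and $n=\lfloor ht/\bar\theta\rfloor$. With probability tending to one as $t\to\infty$,

$$\tau_{rn}<t<\tau_{(r+1)n}.\tag{3.2}$$

For $1\le i\le r+1$ define the independent pieces and their block weights

$$b_i=e^{-\Lambda(\tau_{in}-\tau_{(i-1)n})}\,\Pi(\tau_{(i-1)n},\tau_{in}),\qquad \Delta_{j,i}=\ln\|\pi_j(b_i)\| .$$

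If $j$ is not leading, $\Delta_{j,i}/t$ tends in probability to a negative constant. For leading $j$, (2.4) gives, jointly in $i$, $j$ and $k$,

$$t^{-1/2}\Delta_{j,i}\Longrightarrow B_j(ih)-B_j((i-1)h).\tag{3.3}$$

Let $R_i\ge0$ be the maximum of Lemma 3 taken within the $i$-th piece, and put

$$E_r=\max_{i\le r+1}\Big(R_i+\max_{j\text{ leading}}|\Delta_{j,i}|\Big).$$

By Lemma 3, (3.3) and a union bound,

$$\limsup_{t\to\infty}\mathbb P(E_r>\eta\sqrt t)\le Cr\,e^{-c\eta^2r}\xrightarrow[r\to\infty]{}0\qquad(\eta>0).\tag{3.4}$$

Finally let

$$T_r=\max\sum_{i=1}^r\Delta_{j_i,i},$$

where the maximum is over admissible sequences $(j_1,\dots,j_r)$ of leading blocks. We compare $T_r$ with the norm of the product. In this comparison $r$ is fixed, and constants may depend on it.

*Upper bound.* Write $b_i=\sum_j\pi_j(b_i)+w_i$ with $w_i\in\mathcal R$. All these summands have norm at most $Ce^{R_i}$. Expand $b_r\cdots b_1$ accordingly. A nonzero term contains fewer than $D$ factors $w_i$, and the blocks at its remaining positions form an admissible sequence.

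A term containing a non-leading block has norm at most $\exp(-ct+\sqrt t\,O_P(1))$. This is negligible compared with $e^{T_r}\ge e^{-rE_r}$.

In any other term, assign to each position occupied by a $w_i$ the block of a nearest position that is not. This preserves admissibility and changes the sum of the $\Delta$'s by at most $DE_r$. The factors $w_i$ themselves contribute at most $Ce^{DE_r}$. The number of terms is bounded, so

$$\ln\|b_r\cdots b_1\|\le T_r+2DE_r+O_P(1).\tag{3.5}$$

*Lower bound.* Fix $\varepsilon$ and take $\ell,\delta$ from (3.1). Write $b_i=\omega_ia_iZ_i$. Here $Z_i$ is the product of the first $\ell$ excursions of the piece, $\omega_i$ is their scalar normalization, and $a_i$ is the normalized product of the other excursions. The $Z_i$ are independent of each other and of the $a_i$. The laws of $Z_i$ and $\omega_i$ do not depend on $t$.

Condition on the $a_i$ and consider the multilinear map

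$$(x_1,\dots,x_{r+1})\mapsto a_{r+1}x_{r+1}\cdots a_1x_1 .$$

Start from arguments of norm one that attain its norm, and replace them by $Z_1,\dots,Z_{r+1}$, one at a time. By (3.1), with probability at least $1-(r+1)\varepsilon$ this loses at most a factor $\delta^{r+1}$.

Now apply Lemma 2 and $\|\pi_j(b_i)\|\le\omega_i\|\pi_j(a_i)\|\,\|\pi_j(Z_i)\|$. Since $\varepsilon$ is arbitrary,

$$\ln\|b_{r+1}\cdots b_1\|\ge T_{r+1}-O_P(1)\ge T_r-E_r-O_P(1),\tag{3.6}$$

where $T_{r+1}$ is formed from all $r+1$ pieces.

On the event (3.2), submultiplicativity gives

$$\ln\|b_{r+1}\cdots b_1\|-R_{r+1}\le\ln\|\Pi(t)\|-\Lambda t\le\ln\|b_r\cdots b_1\|+R_{r+1}.\tag{3.7}$$

Together, (3.5)–(3.7) yield

$$\big|\ln\|\Pi(t)\|-\Lambda t-T_r\big|\le(2D+1)E_r+O_P(1).\tag{3.8}$$

### 3.2. Large $t$ limit

For the $k$-th exterior power define

$$\mathcal L_k=\max_{(j_1,\dots,j_p)}\ \max_{0=u_0\le\dots\le u_p=1}\ \sum_{i=1}^p\big[B_{j_i}(u_i)-B_{j_i}(u_{i-1})\big],\tag{3.9}$$

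where the first maximum is over admissible sequences of leading blocks with $p\le D$.

By (3.3), $T_r/\sqrt t$ converges in law, jointly in $k$, to the version of (3.9) in which the switching times are multiples of $h$ and the final time is $rh$. That version tends almost surely to $\mathcal L_k$ as $r\to\infty$, because $B$ is uniformly continuous on $[0,1]$ and there are fewer than $D$ switches. By (3.4) and (3.8),

$$\lim_{r\to\infty}\limsup_{t\to\infty}\mathbb P\big(|\ln\|\Pi(t)\|-\Lambda t-T_r|>\eta\sqrt t\big)=0\qquad(\eta>0).$$

The standard approximation theorem for weak convergence [18, Theorem 3.2] now gives the main result of this section.

**Theorem 1.** *For every ensemble satisfying (2.1), and with $\mathcal L_0=0$,*

$$\big(\sqrt t\,(\mu_k(t)-\lambda_k)\big)_{k=1}^N\ \Longrightarrow\ (\mathcal L_k-\mathcal L_{k-1})_{k=1}^N .$$

Apart from the $\lambda_k$, the ensemble enters only through the covariance of $B$ and the finite lists of admissible sequences.

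### 3.3. Triangular matrices

Let $X$ be lower triangular with diagonal entries $e^{\xi_1},\dots,e^{\xi_N}$. Let the $\xi_i$ and the entries below the diagonal be independent standard normal variables. Then $G$ is the full lower triangular group and all $\lambda_k$ vanish.

The blocks of $\bigwedge^k\mathbb C^N$ are the $k$-element subsets $I$ of $\{1,\dots,N\}$. We have $B_I=\sum_{i\in I}\beta_i$, with independent standard Brownian motions $\beta_i$. A sequence of subsets is admissible exactly when it is componentwise nondecreasing.

Thus (3.9) is the maximal Brownian weight of $k$ non-intersecting paths. By [13, 19, 20] these weights are jointly distributed as the sums of the $k$ largest eigenvalues of the $N\times N$ GUE with weight $e^{-\operatorname{Tr}H^2/2}$. The vector $(\sqrt t\,\mu_k(t))_k$ therefore converges to the GUE spectrum. In contrast, the $\sqrt t\,\nu_k(t)$ are ordered independent normal variables.

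## 4. Stability exponents from the moduli of complex eigenvalues

Eigenvalues do not depend on the off-diagonal blocks, but they do depend on how $\Pi(t)$ permutes the diagonal ones. We first express the spectral radius through block norms and then take the limit.

### 4.1. Reduction to block norms

Let $\bar V$ be the direct sum of the composition factors of $V$ under $G$. Passing to $\bar V$ preserves eigenvalues and increases norms by at most a constant factor. The image $\bar G$ of $G$ in $\mathrm{GL}(\bar V)$ is reductive. Choose a maximal compact subgroup $K\subset\bar G$ and a $K$-invariant inner product.

By Clifford's theorem $\bar V=\bigoplus_jV_j$, where $V_j$ is the isotypic component of the block $j$ under $G^\circ$. An element $g$ of class $\varphi\in F$ maps $V_j$ onto some $V_{\varphi j}$. Let $\|g\|_j$ be the norm of this map. For $g\in G^\circ$ it is comparable to $\|\pi_j(g)\|$. Put

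$$M(g)=\max_j\frac1q\sum_{i=0}^{q-1}\ln\|g\|_{\varphi^ij}.$$

We claim that

$$\ln\rho(\Pi(t))=M(\Pi(t))+O_P(1).\tag{4.1}$$

The inequality $\ln\rho(g)\le M(g)$ holds because $g^q$ preserves each $V_j$. The converse takes three steps.

*Step 1: for each $g\in\bar G$ there is $w\in K^\circ$ with $\ln\rho(gw)\ge M(g)$.*

Fix a maximal torus of $K^\circ$ and a Weyl chamber. The Cartan decomposition gives $g=w_1e^xw_2$, with $w_1\in K$, $w_2\in K^\circ$ and $x$ in the closed chamber. Then $\|g\|_j=e^{\chi_j(x)}$, where $\chi_j$ is the highest weight of $V_j$.

By conjugacy of maximal tori and of chambers, the component of $w_1$ in $K$ contains an element $w_0$ preserving both. Take $w=w_2^{-1}w_0w_1^{-1}\in K^\circ$. Then $gw$ is conjugate to $e^xw_0$. This element maps the highest weight space of $V_j$ onto that of $V_{\varphi j}$ and multiplies all lengths there by $e^{\chi_{\varphi j}(x)}$. Taking its $q$-th power proves the assertion.

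*Step 2: we may assume that Lemma 1 applies to the $X_u$ in $\bar G$.*

Let $T$ be the identity component of the center of $K^\circ$. It is normal in $\bar G$ and acts on each $V_j$ by scalars of modulus one. Multiply the $X_u$ by independent Haar distributed elements of $T$. This multiplies $\Pi(t)$ by an element of $T$, which changes neither $M$ nor $\rho$. For $\rho$ this is seen by taking $q$-th powers.

For the new support $S$, the group $H$ of Lemma 1 contains $T$. It is normal in $\bar G$, since $s(gh^{-1})s^{-1}=(sg)(sh)^{-1}$ for $s\in S$. All elements of $S$ agree modulo $H$, so $\bar G/H$ is commutative. Hence $H$ contains the Zariski closure of $T$ and the commutator subgroup of $\bar G^\circ$. These two generate $\bar G^\circ$.

*Step 3: insertion.*

Take $\ell,\delta$ from Lemma 1 with $d=D$ and $\Omega=K$. Write $\Pi(t)=aZ$ with $Z=\Pi(\ell)$, and condition on $a$.

The coefficients $p_1(y),\dots,p_D(y)$ of the characteristic polynomial of $ay$ are polynomials in $y$ of degree at most $D$. Moreover $\rho(ay)$ is comparable to $\max_i|p_i(y)|^{1/i}$, with constants depending only on $D$. Let $C$ be the component containing $Z$, and let $y_C\in K\cap C$. By Lemma 1 and Step 1, with probability at least $1-Dq\varepsilon$,

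$$\rho(aZ)\ge\delta'\max_{y\in K\cap C}\rho(ay)\ge\delta'e^{M(ay_C)},$$

where $\delta'>0$ does not depend on $a$.

The element $y_C^{-1}Z$ preserves every $V_j$, so $M(aZ)\le M(ay_C)+\ln\|Z\|$. Since $\varepsilon$ is arbitrary, (4.1) follows.

### 4.2. Large $t$ limit

By the definition of $\Lambda_j$ and since $c_n/n\to0$, we have $t^{-1}\ln\|\Pi(t)\|_j\to\Lambda_j$ almost surely. Given $\varphi\in F$, choose $u$ with $\mathbb P(\varphi_u=\varphi)>0$. On this event the ratio of $\|\Pi(t)\|_j$ and $\|\Pi(u,t)\|_{\varphi j}$ is bounded above and below in $t$. Hence $\Lambda_{\varphi j}=\Lambda_j$. So $F$ permutes the leading blocks, and with probability tending to one only they matter in (4.1).

For a leading block we have

$$\ln\|\pi_j(b_r\cdots b_1)\|\le\sum_{i\le r}\Delta_{j,i},\qquad \ln\|\pi_j(b_{r+1}\cdots b_1)\|\ge\sum_{i\le r+1}\Delta_{j,i}-O_P(1).$$

The first bound is submultiplicativity. The second is the proof of (3.6), carried out in the full matrix algebra $\mathcal S_j$. As in (3.7) we obtain

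$$\Big|\ln\|\Pi(t)\|_j-\Lambda t-\sum_{i\le r}\Delta_{j,i}\Big|\le2E_r+O_P(1).\tag{4.2}$$

It remains to control $\varphi_t$. Let $p_0$ be the period of this Markov chain. Along a residue class modulo $p_0$, $\varphi_t$ converges in law to a variable $\varphi$ that is uniform on one cyclic class.

Given the first $r$ pieces, $\varphi_t$ is the state of a fresh copy of the chain after $t-\tau_{rn}$ steps. This number tends to infinity in probability, and $\tau_{rn}$ is a multiple of $p_0$. Thus $\varphi_t$ is asymptotically independent of $(\Delta_{j,i})_{i\le r}$.

Combining (4.1) and (4.2) with the limiting argument of subsection 3.2 gives the main result of this section.

**Theorem 2.** *Assume (2.1), and let $t\to\infty$ in a fixed residue class modulo $p_0$. Jointly in $k$, and jointly with the convergence in Theorem 1,*

$$\sqrt t\sum_{n\le k}\big(\nu_n(t)-\lambda_n\big)\ \Longrightarrow\ \mathcal M_k=\max_{j\text{ leading}}\ \frac1q\sum_{i=0}^{q-1}B_{\varphi^ij}(1),$$

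*where $\varphi$ is independent of $B$. If $G$ is connected, the convergence holds along all $t$, and $\mathcal M_k=\max_{j\text{ leading}}B_j(1)$.*

### 4.3. Comparison of the two limits

**Corollary.** *Assume (2.1).*

*(a) If $\lambda_k>\lambda_{k+1}$ or $k=N$, then $\mathcal L_k=\mathcal M_k$ and this variable is Gaussian. In particular, if the Lyapunov spectrum is simple, both sets of exponents have the same normal fluctuations.*

*(b) Let $G$ be connected. Then $\sqrt t\sum_{n\le k}(\mu_n(t)-\nu_n(t))\to0$ in probability if and only if $B_j\equiv B_{j'}$ for every admissible pair $(j,j')$ of leading blocks. Otherwise $\mathcal L_k$ and $\mathcal M_k$ have different laws.*

*Proof.* (a) For $k=N$ there is only one block. For $k<N$, suppose there are two leading blocks $j\neq j'$. Then $\pi_j\otimes\pi_{j'}$ is a subquotient of $\bigwedge^2V$ with top exponent $2\Lambda$. But the top exponent of $\bigwedge^2V$ is $2\Lambda-(\lambda_k-\lambda_{k+1})$. So there is a single leading block $j$, and $\mathcal L_k=\mathcal M_k=B_j(1)$.

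(b) If the condition holds, all blocks of an admissible sequence carry the same Brownian motion, so $\mathcal L_k=\mathcal M_k$.

Suppose it fails for $(j,j')$. The support of $B$ contains a path with $B(1)=0$ and $B_j(\frac12)>B_{j'}(\frac12)$. On this path $\mathcal L_k>0=\mathcal M_k$. By continuity, $\mathcal L_k>\mathcal M_k$ with positive probability. Since always $\mathcal L_k\ge\mathcal M_k$, the expectations differ. ∎

## 5. Large deviations

We now construct a Zariski dense ensemble for which small eigenvalues are exponentially more likely than a small norm. The product acts on three free groups, which serve as three stacks, and each factor moves a symbol from one stack to the next. A string of symbols can circulate through the stacks, and the possible strings contribute entropy to products with small eigenvalues. A small norm requires almost all symbols to cancel, and we show that this excludes the extra entropy.

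In this section norms refer to the standard representation.

### 5.1. The ensemble

Fix $N\ge8$ and an integer $Q$ with

$$Q^{5/48}\ge e\,(27+9N^2).\tag{5.1}$$

Take symbols $a_1,\dots,a_Q,b$ and their inverses. Attach to each symbol $g$ a unit vector $v_g\in\mathbb R^2$, such that $v_{g^{-1}}\perp v_g$ and all the lines $\mathbb Rv_g$ are distinct. Let $u,u'$ be an orthonormal basis with neither vector orthogonal to any $v_g$. Let $\kappa>0$ be the least of the numbers $|\langle v_g,v_{g'}\rangle|$ with $g'\ne g^{-1}$, $|\langle v_g,u\rangle|$ and $|\langle v_g,u'\rangle|$.

Represent $g$ by the symmetric matrix

$$e^{\alpha}v_gv_g^T+e^{-\alpha}v_{g^{-1}}v_{g^{-1}}^T\in\mathrm{SL}_2(\mathbb R).$$

We take $\alpha$ so large that $\kappa e^\alpha/2\ge e^{0.95\alpha}$ and that the following holds. Whenever $y$ is a unit vector with $|\langle v_g,y\rangle|\ge\kappa/2$, the direction of $gy$ is within $\kappa/2$ of $\pm v_g$. For such $y$ we also have $\|gy\|\ge\kappa e^\alpha/2$.

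Let $\gamma$ be a nonempty reduced word of length $|\gamma|$. By induction, $\gamma u$ and $\gamma u'$ have length at least $e^{0.95\alpha|\gamma|}$, and their directions are within $\kappa/2$ of $\pm v_g$, where $g$ is the leftmost letter. The same applies to the reversed word $\gamma^T$. Therefore

$$\|\gamma\|\le\|\gamma^Tu\|+\|\gamma^Tu'\|\le\frac2\kappa\big(|\langle u,\gamma u\rangle|+|\langle u',\gamma u\rangle|\big)\le\frac4\kappa\|\gamma u\|\le\frac8{\kappa^2}|\langle u,\gamma u\rangle| .$$

Write $[\gamma_1,\gamma_2,\gamma_3]=(\gamma_1\otimes\gamma_2\otimes\gamma_3)\oplus1_{N-8}\in\mathrm{SL}_N(\mathbb R)$, and put $\omega=(u\otimes u\otimes u)\oplus0$ and $c_1=(\kappa^2/8)^3$. Every $\Gamma=[\gamma_1,\gamma_2,\gamma_3]$ then satisfies

$$\|\Gamma\|\ge e^{0.95\alpha(|\gamma_1|+|\gamma_2|+|\gamma_3|)},\qquad|\langle\omega,\Gamma\omega\rangle|\ge c_1\|\Gamma\|.\tag{5.2}$$

The *ordinary letters* of our alphabet are, for $1\le s\le Q$,

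$$x_s=[a_s^{-1},a_s,b],\qquad y_s=[b,a_s^{-1},a_s],\qquad z_s=[a_s,b,a_s^{-1}].$$

To obtain Zariski density we add a few *extra letters* from the set

$$\mathcal O=\{f\in\mathrm{SL}_N(\mathbb R):\|A^{-1}f-\omega\omega^T\|<c_1^2/20\}.$$

Here $A\ge4e^\alpha/c_1$ is so large that this open set is nonempty.

Suppose the Zariski closure of the semigroup generated so far is a proper subgroup. Its identity component is nontrivial, hence not normal in $\mathrm{SL}_N$, so some $f\in\mathcal O$ does not normalize it. Adding $f$ increases the dimension of the closure. Thus at most $N^2$ extra letters give Zariski density.

Let $X$ be uniform on the resulting alphabet. Probabilities at time $t$ are then proportional to numbers of words of length $t$.

Let $y$ be a unit vector within $c_1/2$ of $\pm\omega$, and let $f\in\mathcal O$. By (5.2), $|\langle\omega,\Gamma y\rangle|\ge c_1\|\Gamma\|/2$. Hence $\|f\Gamma y\|\ge Ac_1\|\Gamma\|/4\ge e^\alpha\|\Gamma\|$, and the direction of $f\Gamma y$ is again within $c_1/2$ of $\pm\omega$. Iterating from $y=\omega$, we get for extra letters $f_1,\dots,f_p$

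$$\|\Gamma_pf_p\Gamma_{p-1}\cdots f_1\Gamma_0\|\ge\frac{c_1}2\,e^{\alpha p}\prod_{i=0}^p\|\Gamma_i\|.\tag{5.3}$$

### 5.2. Words with small eigenvalues

For a string $\mathbf s=(s_1,\dots,s_m)$ let $\bar{\mathbf s}$ be its reversal. Put $x_{\mathbf s}=x_{s_1}\cdots x_{s_m}$, and define $y_{\mathbf s},z_{\mathbf s},a_{\mathbf s}$ in the same way. Free reduction gives

$$x_{\mathbf s}\,y_{\bar{\mathbf s}}\,z_{\mathbf s}\,x_{\bar{\mathbf s}}\,y_{\mathbf s}\,z_{\bar{\mathbf s}}=\big[a_{\bar{\mathbf s}}^{-1}\,b^{2m}\,a_{\bar{\mathbf s}},\ b^{2m},\ b^{2m}\big].\tag{5.4}$$

For $t=6m$ we thus have $Q^{t/6}$ words with the same eigenvalues. Their vector of stability exponents $\nu^*$ does not depend on $t$, and $\nu_1^*=\alpha$.

### 5.3. Words with small norm

Consider a word of length $t$ with $p$ extra letters. Each ordinary letter has one $b$ and two *slots* holding a symbol $a_s^{\pm1}$. In each of the three components, freely reduce every segment between extra letters. This matches some of the slots in pairs, and within one component the matching is non-crossing.

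No $b$ ever cancels, since $b^{-1}$ does not occur. Consequently no $b$ lies between two matched slots in the same component.

Let $U$ be the number of unmatched slots. The total reduced length is $t-p+U$. By (5.2) and (5.3) the norm of the word is at least $(c_1/2)e^{0.95\alpha(t+U)}$. So for large $t$,

$$\mu_1(t)\le1.05\,\alpha\quad\text{implies}\quad U\le t/8 .\tag{5.5}$$

Join two ordinary letters by an edge when a slot of one is matched to a slot of the other. We claim that this graph is a forest.

A letter of type $x$ can be matched only to a $z$ in the first component and only to a $y$ in the second. Suppose both partners lie to its right. If the $y$ is nearer, its $b$ separates the matched pair in the first component. If the $z$ is nearer, its $b$ separates the matched pair in the second. Both cases are impossible. By cyclic symmetry no letter has two partners to its right. The leftmost vertex of a cycle would have two, which proves the claim.

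The forest has $t-p$ vertices and $t-p-U/2$ edges, hence $U/2$ components. The label $s$ is constant on each of them. A word is therefore determined by three pieces of data:

- for each position, its type $x$, $y$, $z$ or its extra letter;
- for each slot, whether it opens a pair, closes a pair or is unmatched;
- one label for each component of the forest.

By (5.5), the number of words with $\mu_1(t)\le1.05\,\alpha$ is at most

$$(3+N^2)^t\,9^t\,Q^{t/16}.$$

By (5.1) this is at most $e^{-t}Q^{t/6}$. Comparing with subsection 5.2, we obtain the following result.

**Theorem 3.** *For every $N\ge8$ there is a finitely supported ensemble in $\mathrm{SL}_N(\mathbb R)$, generating a Zariski dense semigroup, and a vector $\nu^*$ with $\nu_1^*>0$, such that for all large $t$ divisible by $6$*

$$\mathbb P\big((\nu_n(t))_n=\nu^*\big)\ \ge\ e^t\;\mathbb P\big(\mu_1(t)\le1.05\,\nu_1^*\big),$$

*and the left side is at least $e^{-Ct}$. Hence the Lyapunov and stability exponents do not satisfy large deviation principles with a common rate function. This holds both for the full vectors and for their first components.*

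To see the last assertion, suppose $I$ were a common rate function. The upper bound for the compact set $\{\nu^*\}$ shows that the left side has exponential rate at most $-I(\nu^*)$. In particular $I(\nu^*)<\infty$. The lower bound for the open set $\{\mu_1<1.05\,\nu_1^*\}$ shows that the right side has rate at least $1-I(\nu^*)$. This is a contradiction. The argument for the first components is identical.

## 6. Conclusions

The agreement between singular values and eigenvalue moduli found in [3] can be tested on three scales. At the level of the law of large numbers it holds for every ensemble satisfying (2.1), by [5]. At the level of fluctuations, Theorems 1 and 2 give both limit laws for every such ensemble. They coincide and are normal when the spectrum is simple. In a degenerate spectrum the singular values can gain by switching between blocks, which the eigenvalues cannot do. At the level of large deviations the agreement fails even for Zariski dense ensembles.

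Our proof of Theorem 1 gives no rate of convergence. We also do not know whether the stability exponents always satisfy a large deviation principle with a rate function of their own, or whether Sert's conjecture holds in $\mathrm{SL}_N(\mathbb R)$ for $3\le N\le7$.

## Appendix A. Non-concentration of random words

We prove Lemma 1 by adapting Furstenberg's argument with subspaces of maximal mass [21]. Replace $g$ by $\bigoplus_{i=0}^d g^{\otimes i}$, so that the polynomials become linear forms. Let $P_\ell$ be the law of $Z_\ell\cdots Z_1$, and put

$$q_i(\ell)=\sup\{P_\ell(L):L\text{ a linear space of matrices},\ \dim L\le i\}.$$

We have

$$P_\ell(L)=\int P_{\ell-m}(g^{-1}L)\,P_m(dg),\tag{A.1}$$

so $q_i(\ell)$ decreases to a limit $q_i$. Clearly $q_0=0$. Let $i$ be the least index with $q_i>0$. We first show that

$$i\ge\dim\operatorname{span}G_1^\circ .\tag{A.2}$$

Two distinct spaces of dimension $i$ intersect in a set of mass at most $q_{i-1}(\ell)$, which tends to zero. Hence, for large $\ell$, at most $J=\lceil4/q_i\rceil$ spaces of dimension $i$ have $P_\ell$-mass at least $q_i/2$.

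Choose spaces $L_\ell$ of dimension $i$ with $P_\ell(L_\ell)\to q_i$, and fix $m$. For $L=L_\ell$, the integrand in (A.1) is at most $q_i(\ell-m)\to q_i$. So it tends to $q_i$ in $P_m$-probability. It follows that, for independent $g_0,\dots,g_J$ with law $P_m$, two of the spaces $g_0^{-1}L_\ell,\dots,g_J^{-1}L_\ell$ coincide with probability tending to one.

This last property is unchanged if $L_\ell$ is multiplied on the right by an invertible matrix. Since $L_\ell$ contains an invertible matrix, we may assume $1\in L_\ell$. Pass to a subsequence, independent of $m$, along which $L_\ell\to L$ in the Grassmannian. Then $1\in L$.

Coincidence of two of the spaces is a closed condition. By Fatou's lemma it holds for $L$ almost surely, and therefore for all $g_0,\dots,g_J\in S^m$. Thus the set

$$\mathcal F_m=\{g^{-1}L:g\in S^m\}$$

has at most $J$ elements, for every $m$.

For $h\in S^{m'}$ we have $h^{-1}\mathcal F_m\subset\mathcal F_{m+m'}$. So $|\mathcal F_m|$ is nondecreasing and eventually constant, and for large $m$ these inclusions are equalities. Then $h'h^{-1}\mathcal F_m=\mathcal F_m$ for all $h,h'\in S^{m'}$ and all $m'$. Hence $H$ permutes the finite set $\mathcal F_m$, and the connected group $G_1^\circ\subset H$ fixes each of its elements. An element $g^{-1}L$ contains $g^{-1}$, so it contains $G_1^\circ g^{-1}$. This proves (A.2).

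Now let $p$ be a linear form that does not vanish identically on a component $C$. Its zeros in $C$ span a space of dimension less than $\dim\operatorname{span}C=\dim\operatorname{span}G_1^\circ$. By (A.2) we can fix $\ell$ such that

$$\mathbb P(Z\in C,\ p(Z)=0)\le\varepsilon/2$$

for all such $p$ and $C$.

If no $\delta$ had the required property, there would be a component $C$ and forms $p_n$ of norm one on $\operatorname{span}C$ with $\mathbb P(Z\in C,\ |p_n(Z)|<1/n)>\varepsilon$. A subsequence converges to a form $p$ of norm one. Fatou's lemma then gives $\mathbb P(Z\in C,\ p(Z)=0)\ge\varepsilon$, a contradiction. ∎

## Appendix B. Absence of cancellations in the algebra

We prove Lemma 2. Put $\mathcal R^0=\mathcal A$. Consider the nonzero products

$$y_r\,e_{j_r}\,y_{r-1}\cdots y_1\,e_{j_1}\,y_0,\qquad y_i\in\mathcal R^{n_i}.$$

They exist by admissibility, and each $n_i$ is less than $D$. Fix one for which $n_0+\dots+n_r$ is maximal.

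The multilinear map $\Psi(z_1,\dots,z_r)=y_rz_ry_{r-1}\cdots z_1y_0$ on $\mathcal S_{j_1}\times\dots\times\mathcal S_{j_r}$ is nonzero. So there are matrix units $E_i\in\mathcal S_{j_i}$ with $\Psi(E_1,\dots,E_r)\ne0$.

Let $\alpha_i$ be an entry of $\pi_{j_i}(a_i)$ of largest modulus, so that $|\alpha_i|\ge c\|\pi_{j_i}(a_i)\|$. There are matrix units $f_i,f_i'\in\mathcal S_{j_i}$ with

$$f_ia_if_i'=\alpha_iE_i+w_i,\qquad w_i\in e_{j_i}\mathcal R .$$

Expand the product $y_r(f_ra_rf_r')y_{r-1}\cdots(f_1a_1f_1')y_0$. We have

$$E_iy_{i-1}\in e_{j_i}\mathcal R^{n_{i-1}},\qquad w_iy_{i-1}\in e_{j_i}\mathcal R^{n_{i-1}+1}.$$

By maximality, every term containing some $w_i$ vanishes. The product therefore equals

$$\alpha_1\cdots\alpha_r\,\Psi(E_1,\dots,E_r).$$

It also has the form $x_{r+1}a_rx_r\cdots a_1x_1$, where the $x_i$ belong to a fixed finite subset of $\mathcal A$. This proves the lemma. ∎

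## Appendix C. The maximal inequality

We prove Lemma 3. Fix a block $j$ and put

$$A(i,i')=e^{-\Lambda_j(\tau_{i'}-\tau_i)}\pi_j(\Pi(\tau_i,\tau_{i'})).$$

There is a constant $K_0$ such that, for all $b\in\mathcal S_j$ and $0\le i\le n$, each of the events

$$\|A(0,i)\,b\|\ge e^{-K_0\sqrt n}\|b\|,\qquad \|b\,A(0,i)\|\ge e^{-K_0\sqrt n}\|b\|\tag{C.1}$$

has probability at least $1/2$.

To see this, take $\ell$ from (3.1) with $\varepsilon=1/4$. For $i\ge\ell$ apply (3.1) to the map $x\mapsto A(\ell,i)\pi_j(x)b$. Its norm is at least $c\|A(\ell,i)\|\,\|b\|$, because $\mathcal S_j$ is a full matrix algebra. By (2.4) the variables $n^{-1/2}\ln\|A(\ell,i)\|$ with $\ell\le i\le n$ are tight, and the scalar $e^{-\Lambda_j\tau_\ell}$ has a fixed law. This proves the bound for the first event. For the second, split off the last $\ell$ excursions instead. For $i<\ell$, use the tightness of the inverse of $A(0,i)$ in $\mathcal S_j$.

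Let $Q_j=\max_{0\le i\le i'\le n}\ln\|A(i,i')\|$. Stop at the first $i'$ for which some $i\le i'$ has $\ln\|A(i,i')\|>x\sqrt n$. The first bound in (C.1), applied to the later excursions, gives

$$\mathbb P(Q_j>x\sqrt n)\le2\,\mathbb P\Big(\max_i\ln\|A(i,n)\|>(x-K_0)\sqrt n\Big).$$

Next take the largest $i$ at which this last threshold is exceeded, and apply the second bound in (C.1) to the earlier excursions. We obtain

$$\mathbb P(Q_j>x\sqrt n)\le4\,\mathbb P\big(\ln\|A(0,n)\|>(x-2K_0)\sqrt n\big).$$

By (2.4), the upper limit of the right side is at most $Ce^{-cx^2}$.

Finally, split each $e^{-\Lambda\theta_i}Y_i$ into its components in the $\mathcal S_j$ and in $\mathcal R$, and expand a product of consecutive factors. A nonzero term has fewer than $D$ radical factors. They separate at most $D$ runs, each lying in a single block. So there are at most $(Cn)^D$ nonzero terms.

A run in block $j$ has norm at most $e^{Q_j}$, since $\Lambda_j\le\Lambda$. A radical factor has norm at most $Ce^{Cc_i}$. The same bound holds for the incomplete excursions at the two ends of an arbitrary time interval. Hence

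$$R(n)\le D\max_j\max(Q_j,0)+C\Big(1+\ln n+\max_{i\le n}c_i\Big),$$

and (2.3) completes the proof. ∎

## References

[1] H. Furstenberg and H. Kesten, Products of random matrices, *Ann. Math. Statist.* **31** (1960) 457.

[2] I. Goldhirsch, P.-L. Sulem and S. A. Orszag, Stability and Lyapunov stability of dynamical systems, *Physica D* **27** (1987) 311.

[3] G. Akemann, Z. Burda and M. Kieburg, Universal distribution of Lyapunov exponents for products of Ginibre matrices, *J. Phys. A* **47** (2014) 395202, arXiv:1406.0803.

[4] N. K. Reddy, Equality of Lyapunov and stability exponents for products of isotropic random matrices, *Int. Math. Res. Not.* (2019) 606.

[5] R. Aoun and C. Sert, Law of large numbers for the spectral radius of random matrix products, *Amer. J. Math.* **143** (2021) 995.

[6] É. Le Page, Théorèmes limites pour les produits de matrices aléatoires, *Lecture Notes in Math.* **928** (1982) 258.

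[7] Y. Guivarc'h and A. Raugi, Frontière de Furstenberg, propriétés de contraction et théorèmes de convergence, *Z. Wahrsch. Verw. Gebiete* **69** (1985) 187.

[8] I. Ya. Goldsheid and Y. Guivarc'h, Zariski closure and the dimension of the Gaussian law of the product of random matrices I, *Probab. Theory Relat. Fields* **105** (1996) 109.

[9] Y. Benoist and J.-F. Quint, Central limit theorem for linear groups, *Ann. Probab.* **44** (2016) 1308.

[10] R. Aoun, The central limit theorem for eigenvalues, *Proc. Amer. Math. Soc.* **149** (2021) 859.

[11] P. G. Barrientos and D. Malicet, Limit theorems for random matrix products with a simple top Lyapunov exponent, arXiv:2610.12678.

[12] A. K. Grincevičius, A central limit theorem for the group of linear transformations of the real axis, *Soviet Math. Dokl.* **15** (1974) 1512.

[13] P. Bougerol and T. Jeulin, Paths in Weyl chambers and random matrices, *Probab. Theory Relat. Fields* **124** (2002) 517.

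[14] C. Sert, Large deviation principle for random matrix products, *Ann. Probab.* **47** (2019) 1335.

[15] A. Boulanger, P. Mathieu, C. Sert and A. Sisto, Large deviations for random walks on Gromov-hyperbolic spaces, *Ann. Sci. Éc. Norm. Supér.* **56** (2023) 885.

[16] H. Abels, G. A. Margulis and G. A. Soifer, Semigroups containing proximal linear maps, *Israel J. Math.* **91** (1995) 1.

[17] H. Furstenberg and Y. Kifer, Random matrix products and measures on projective spaces, *Israel J. Math.* **46** (1983) 12.

[18] P. Billingsley, *Convergence of Probability Measures*, 2nd ed., Wiley, 1999.

[19] N. O'Connell and M. Yor, A representation for non-colliding random walks, *Electron. Commun. Probab.* **7** (2002) 1.

[20] Y. Doumerc, A note on representations of eigenvalues of classical Gaussian matrices, *Lecture Notes in Math.* **1832** (2003) 370.

[21] H. Furstenberg, Noncommuting random products, *Trans. Amer. Math. Soc.* **108** (1963) 377.
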